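\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\p}{\partial}
\newcommand{\ddbar}{i\partial\overline{\partial}}
\newcommand{\vol}{\Omega\wedge\overline{\Omega}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Closing the cusps of K\"ahler-Einstein surfaces]{Closing the cusps of K\"ahler-Einstein surfaces:\\ Taub-NUT and Tian-Yau bubbles}
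\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the K\"ahler-Einstein metrics on a family of canonically polarized surfaces with smooth total space and normal log canonical central fiber. We determine the bubbles at every singular point where the metrics collapse. At a cusp singularity $T_{p,q,r}$, exactly $p+q+r$ Taub-NUT spaces bubble off, with curvature of order $|{\log|\sigma|}|^2\log|{\log|\sigma|}|$ in the smoothing parameter $\sigma$. At a simple elliptic singularity there is one Tian-Yau bubble, and we obtain the optimal rate of convergence. This extends and sharpens a theorem of Fu, Hein and Jiang.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the Main Theorem}

For small $\sigma\neq0$, each of the two equations
\begin{equation}\label{eq:examples}
z_1^6+z_2^6+z_3^6+z_1^3+z_2^3+z_3^3=\sigma,\qquad z_1^6+z_2^6+z_3^6+z_1z_2z_3=\sigma
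\end{equation}
defines a smooth sextic in $\mathbb{CP}^3$, which acquires one singular point at $\sigma=0$. In both families the K\"ahler-Einstein metrics develop a complete end of finite volume. In the first family the end is modeled on the complex hyperbolic plane, and Fu-Hein-Jiang \cite{FHJ} proved that it is closed off by a Tian-Yau space. In the second it is modeled on a cusp of a Hilbert modular surface. We will see that $18$ Taub-NUT spaces bubble off there.

More generally, let $\cX\to\mathbb{D}$ be a projective family of surfaces over a disk such that
\begin{itemize}
\item $\cX$ is smooth and $K_{\cX/\mathbb D}$ is relatively ample;
\item $\cX_\sigma$ is smooth for $\sigma\neq0$, and $\cX_0$ is normal and log canonical.
\end{itemize}
A general pencil through any normal log canonical surface of degree at least $5$ in $\mathbb{CP}^3$ is an example. Let $\omega_\sigma$ be the K\"ahler metric on $\cX_\sigma$ with ${\rm Ric}(\omega_\sigma)=-\omega_\sigma$ \cite{Aubin,Yau}. By \cite{Song}, $\omega_\sigma$ converges locally smoothly on $\cX_0^{reg}$ to a K\"ahler-Einstein metric $\omega_0$. Near a Du Val point, $\omega_0$ is an orbifold metric. Near any other singular point $o$, it is complete and smoothly asymptotic to a locally symmetric end of finite volume \cite{Kob,DFS}. By \cite{KSB,Saito,Karras,AGV}, after multiplying $\sigma$ by a constant, there are coordinates on $\cX$ at such a point $o$ in which
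\begin{equation}\label{eq:normalform}
\sigma=f(z)=z_1^{p_1}+z_2^{p_2}+z_3^{p_3}+\lambda z_1z_2z_3,\qquad \frac1{p_1}+\frac1{p_2}+\frac1{p_3}\leq1.
\end{equation}
If equality holds, $o$ is \emph{simple elliptic}. Otherwise $o$ is a \emph{cusp singularity}, and we take $\lambda=1$. Put
\[
L:=-\log|\sigma|^2.
\]
Let $\omega_{TN}$ be the Taub-NUT metric on $\C^2$. In the simple elliptic case, let $\omega_{TY}$ be the $\ddbar$-exact Tian-Yau metric on $\{f=1\}$. Both are normalized in Section \ref{ss:models}.

\begin{mtheorem}
Let $o$ be a singular point of $\cX_0$ which is not Du Val. Fix $R>0$ and $k\in\mathbb N$. The following hold as $\sigma\to0$.
\begin{enumerate}
\item Suppose that $o$ is a cusp singularity. Let $x$ be one of the $p_j$ points where $\cX_\sigma$ meets the $z_j$-axis, $j\in\{1,2,3\}$. There are a holomorphic embedding $\Phi:B_R(0)\subset\C^2\to\cX_\sigma$ with $\Phi(0)=x$ and a scale $\epsilon$ such that
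\[
\|\epsilon^{-1}\Phi^*\omega_\sigma-\omega_{TN}\|_{C^k}=O\Big(\frac1{\log L}\Big),\qquad \epsilon=\frac{c_j+o(1)}{L^2\log L}.
\]
The constant $c_j>0$ depends only on $j$ and $(p_1,p_2,p_3)$.
\item Suppose that $o$ is simple elliptic. Define $\Phi(z):=(\sigma^{1/p_j}z_j)_j$ on $\{f=1\}\cap B_R(0)$. There is a scale $\epsilon$ such that, with $c>0$ depending only on $f$,
\[
\|\epsilon^{-1}\Phi^*\omega_\sigma-\omega_{TY}\|_{C^k}=O(L^{-3/2}),\qquad \epsilon=cL^{-3/2}(1+O(L^{-1})).
\]
\item There are no other bubbles at $o$. Precisely, the images of the above maps $\Phi$ are disjoint, and their union $\mathcal U_{\sigma,R}$ satisfies
\[
\lim_{R\to\infty}\lim_{r\to0}\lim_{\sigma\to0}\int_{(\cX_\sigma\cap\{|z|\leq r\})\setminus\mathcal U_{\sigma,R}}|{\rm Rm}(\omega_\sigma)|^2=0.
\]
In both cases the $L^2$-curvature lost at $o$ is $8\pi^2(p_1+p_2+p_3)$.
\end{enumerate}
\end{mtheorem}

Here $|{\rm Rm}|$ is normalized so that $\int|{\rm Rm}|^2=8\pi^2\chi$ on closed Einstein $4$-manifolds. The surface $\cX_0$ may have any number of singular points, of mixed types, and needs no symmetry.

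The Main Theorem of \cite{FHJ} concerns the first family in \eqref{eq:examples}. It gives the error $O(L^{-1+\eta})$ in $C^0$, for every $\eta>0$, at the scale $cL^{-3/2}$. At that scale, (2) gives $O(L^{-1})$ in every $C^k$. At the adjusted scale $\epsilon$ it gives the exponent $-3/2$ suggested in \cite[Section 5.2]{FHJ}. This exponent is optimal for $k\geq2$, because $\epsilon^{-1}\omega_\sigma$ has Ricci curvature $-\epsilon$.

The main new statement is (1), where the geometry is different. Set $a_j:=\log|z_j|/\log|\sigma|$. The region that closes the end lies over the boundary $\cB$ of a tetrahedron in $a$-space, with one vertex removed. Over the open faces, $\omega_\sigma$ collapses along $2$-tori to the Hessian metric of a solution of $\det D^2u=e^u$ (Proposition \ref{p:conv}). The bubbles gather in three clusters, at the points $P_j$ where $u$ is smallest along the three compact edges. The constant in (1) is $c_j=2\pi e^{u(P_j)/2}/p_j$.

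\subsection{Related work and possible generalizations}

Several independent elliptic points, and cusps of Hilbert modular type, are both listed as open directions in \cite[Section 1.2]{FHJ}. Li-Liu-Viaclovsky \cite{LLV} have since carried out the gluing of \cite{FHJ} in all dimensions, for Cheng-Yau metrics on domains exhausting a Tian-Yau space. Tian-Yau bubbles appeared earlier in \cite{BG,HSVZ}. In all of these papers the collapsed limit is one-dimensional. For cusp singularities, Y. Jiang \cite{Jiang} conjectures a relation between the bubbles and Type III degenerations. We know of no earlier determination of the bubbles in this case. The picture in (1) resembles the collapsing Ricci-flat K3 surfaces of Gross-Wilson \cite{GW}, which are built from the Ooguri-Vafa metric \cite{OV}.

One would like to describe every degeneration of stable surfaces, and we do not achieve this. If $\cX$ is singular, further cusp singularities occur, and we expect that clusters can merge into other instantons. We do not treat non-normal central fibers. We also add nothing at Du Val points, where there is no collapsing; see \cite{BR,Spotti}.

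\subsection{Outline of the proof}

We estimate the K\"ahler-Einstein potential directly on the Milnor fiber, using only that it is bounded on the boundary. Thus different singular points do not interact, and the gluing obstruction of \cite{FHJ} does not arise. Section \ref{s:elliptic} proves (2) with barriers made from the horn metrics of \cite{FHJ}.

Section \ref{s:limit} finds the limit $u$ of the potential at a cusp singularity. The strategy of proving $C^0$ convergence to a convex function and then applying Savin's theorem is due to Y. Li \cite{Li} in the Calabi-Yau setting. In that setting, real Monge-Amp\`ere equations on the boundary of a polytope were solved under a symmetry assumption in \cite{Li,HJMM}. Andreasson-Hultgren \cite{AH} showed that without symmetry there are obstructions, and that the singular set should be treated as an unknown. We use a reflection argument in place of symmetry, which works for all $(p_1,p_2,p_3)$. A monodromy argument then shows that the three points $P_j$ are distinct.

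Section \ref{s:nuts} shows that near $P_j$ the potential is exponentially close to a circle invariant solution. A Legendre transform turns the equation for that solution into a perturbation of the Laplace equation on $\R^3$, as in the Gibbons-Hawking ansatz. Comparison with the Ooguri-Vafa potential yields the Taub-NUT spaces and their scale. The Chern-Gauss-Bonnet formula excludes further bubbles.

\section{Building blocks}

\subsection{The local equation}

Write $f_j=\p f/\p z_j$ and let $\Omega=dz_1\wedge dz_2/f_3$ be the residue form. Fix a small $\rho>0$ and put $\cY_\sigma:=\{f=\sigma,\ |z|\leq\rho\}$. Define $\psi$ by $\omega_\sigma^2=2e^\psi\vol$. The Einstein condition says that $\omega_\sigma=\ddbar\psi$, so
\begin{equation}\label{eq:MA}
(\ddbar\psi)^2=2e^\psi\,\vol.
\end{equation}
This equation obeys the comparison principle. Since $\omega_\sigma\to\omega_0$, the function $\psi$ is bounded independently of $\sigma$ on $\{\rho'\leq|z|\leq\rho\}$ for each $\rho'>0$.

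Throughout, $|\sigma|$ is small, $c,C>0$ denote constants independent of $\sigma$, and $\Delta={\rm tr}\,\ddbar$ on K\"ahler manifolds.

\subsection{Standard estimates}

We use the following known results.

\smallskip
\noindent{\bf(A)} (Savin \cite{Savin}, followed by Schauder estimates.) Let $\omega$ be a K\"ahler metric on a coordinate ball. Suppose that the metric, its inverse and the complex structure satisfy fixed $C^\infty$ bounds. Let $v$ be smooth with $\omega+\ddbar v>0$ and $(\omega+\ddbar v)^2=e^{\mu v+g}\omega^2$, where $\mu\geq0$ is a bounded constant. If $\delta:=\|v\|_{C^0}+\|g\|_{C^{k+3}}$ is small enough, then $\|v\|_{C^k}\leq C\delta$ on the half ball.

\smallskip
\noindent{\bf(B)} (Cheng-Yau \cite{CY}.) Let $B(x,r)$ be a relatively compact ball with ${\rm Ric}\geq-r^{-2}$. If $v\geq0$ and $\Delta v=\mu$ is a constant $\geq 0$, then $|\nabla v|(x)\leq C(v(x)/r+\mu r)$. If $\Delta v=v$ and $r\leq1$, then $|\nabla v|(x)\leq Cr^{-1}\sup|v|$. Both statements reduce to the harmonic case on the product with an interval.

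\smallskip
\noindent{\bf(C)} (Weak Harnack inequality \cite{SC}.) There is $\alpha>0$ such that, if $v\geq0$ is superharmonic on a relatively compact ball $B(x,4r)$ with ${\rm Ric}\geq-r^{-2}$, then the mean of $v^\alpha$ over $B(x,r)$ is at most $C\inf_{B(x,r)}v^\alpha$.

\smallskip
\noindent{\bf(D)} (Guan-Li \cite{GL}.) On a compact complex manifold with smooth boundary, an equation of the form \eqref{eq:MA} that has a smooth strictly plurisubharmonic (psh) subsolution has a smooth solution with the same boundary values.

\smallskip
\noindent{\bf(E)} (See \cite{Figalli}.) Call a convex function $v$ on a planar domain a \emph{subsolution} if $\det D^2v\geq e^v$ almost everywhere, or equivalently in the sense of Alexandrov. Subsolutions are preserved by maxima and locally uniform limits, and they obey the comparison principle. Since the dimension is two, they are strictly convex, and solutions are smooth. On a relatively compact disk, a subsolution can be replaced by the solution with the same boundary values. The result is a subsolution which is at least as large. We call this \emph{lifting}.

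\subsection{The two gravitational instantons}\label{ss:models}

For $(\zeta,\zeta')\in\C^2$, define $y\in\R^3$ by
\[
y_1+iy_2=\zeta\zeta',\qquad|\zeta|^2=(|y|+y_3)e^{y_3},\qquad|\zeta'|^2=(|y|-y_3)e^{-y_3}.
\]
By LeBrun \cite{LeBrun}, $\phi_{TN}:=|y|+\frac12(y_1^2+y_3^2)$ is a smooth potential of a Taub-NUT metric $\omega_{TN}=\ddbar\phi_{TN}$. Its complex Hessian has determinant $1/4$. Direct differentiation shows that, for $\zeta\zeta'\neq0$,
\begin{equation}\label{eq:TN}
\phi_{TN}=\max_{y_3}\big(y_3\log|\zeta|^2-\Gamma_{TN}(y)\big),\quad \Gamma_{TN}(y):=y_3\log(y_3+|y|)-|y|+\tfrac12(y_3^2-y_1^2),
\end{equation}
where $y_1+iy_2=\zeta\zeta'$ is held fixed. Note that $\p_3^2\Gamma_{TN}=1+1/|y|$.

In the simple elliptic case, $M:=\{f=1\}$ is the complement of a smooth anticanonical curve in a smooth del Pezzo surface of degree $1$, $2$ or $3$. By \cite{TY,Hein,HSVZ} (see \cite[Theorem 2.1]{LLV} for this formulation), $M$ carries a complete metric $\omega_{TY}=\ddbar\phi$ with $\omega_{TY}^2=2\vol$ and the following asymptotics. At infinity, $\phi$ and the complex structure agree with those of the Calabi model, whose potential is $c(\log h)^{3/2}$, up to $O(e^{-c\sqrt{\log h}})$ with all derivatives. Here $h$ is a Hermitian norm squared on the cone $\{f=0\}$. Put $t:=\max(\phi,1)^{2/3}$. We read off these properties from the model.
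\begin{itemize}
\item $t=c_0\log\sum|z_j|^{2p_j}+O(1)$ for some $c_0>0$, and distance grows like $t^{3/4}$.
\item $|\p\phi|^2=3\phi+O(e^{-c\sqrt t})$ with all derivatives. Hence $\Delta g(t)=\frac43(\sqrt t\,g')'$ up to exponentially small errors.
\item At the length scale $t^{3/4}$, the metric has bounded geometry on local universal covers, and $\log t$ has bounded derivatives. The level sets of $t$ have diameter $O(t^{1/4})$.
\end{itemize}
There is also a smooth function $\Theta$ on $M$ with
\begin{equation}\label{eq:Theta}
\Delta\Theta\geq ct^{-7/4},\qquad|\Theta|\leq C\sqrt t,\qquad|\ddbar\Theta|\leq C/t.
\end{equation}
Indeed, the increasing function $\sqrt t+t^{-1/4}$ works for large $t$. We join it to $\eta\phi+const$, with $\eta>0$ small, by a regularized maximum near a level set.

\section{The Tian-Yau bubble at a simple elliptic point}\label{s:elliptic}

We prove part (2). The scaling $\Phi$ preserves $|\Omega|$, so we may regard $\psi$ as a solution of \eqref{eq:MA} on $\{t\leq T\}\subset M$. Here $T:=c_0L-C$, and $|\psi|\leq C$ on $\{t=T\}$.

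Define $G(s)$ by $\int_0^G(e^y-1)^{-1/3}dy=\frac32s^{2/3}$. This is the horn potential of \cite[Section 2.4]{FHJ}. It extends analytically across $0$ with $G(s)=s+O(s^2)$, and
\[
G'=s^{-1/3}(e^G-1)^{1/3},\qquad G'(G'+3sG'')=e^G.
\]
It blows up at a finite $s_*$, where $G=-3\log(s_*-s)+O(1)$. These formulas show that $G'G''e^{-G}$ is bounded. Hence $\Psi_\epsilon:=G(\epsilon\phi)+2\log\epsilon$ is strictly psh for small $\epsilon$, and
\begin{equation}\label{eq:approx}
(\ddbar\Psi_\epsilon)^2=\epsilon^2G'\big(G'+\epsilon|\p\phi|^2G''\big)\omega_{TY}^2=\big(1+O(\epsilon e^{-c\sqrt t})\big)e^{\Psi_\epsilon}\omega_{TY}^2.
\end{equation}

\begin{lemma}\label{l:ell}
There is $\epsilon=s_*T^{-3/2}(1+O(T^{-1}))$ such that $|\psi-\Psi_\epsilon|\leq CT^{-5/2}$ on $\{t\leq T/2\}$.
\end{lemma}

\begin{proof}
For $\epsilon(b):=s_*(T+b)^{-3/2}$ we have $\Psi_{\epsilon(b)}=-3\log b+O(1)$ on $\{t=T\}$. By \eqref{eq:approx} and the comparison principle, for a large constant $b$,
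\[
\Psi_{\epsilon(b)}-CT^{-3/2}\leq\psi\leq\Psi_{\epsilon(1/b)}+CT^{-3/2}.
\]
On $\{t\leq3T/4\}$ we have $1\leq\epsilon\p_\epsilon\Psi_\epsilon\leq C$. So we can choose $\epsilon$ of the stated form such that $v:=\psi-\Psi_\epsilon$ is $O(T^{-1})$ on this set and vanishes at a point of $\Sigma:=\{t=T/2\}$.

Apply (A) on local universal covers near $\Sigma$. All derivatives of $v$ with respect to $\epsilon\omega_{TY}$ are then $O(T^{-1})$. In this metric $\Sigma$ has bounded curvature and diameter $d=O(T^{-1/2})$. The Green's function bound on $\Sigma$, and the fact that $\Delta_\Sigma v$ has mean zero, give
\[
\sup_\Sigma|v|\leq Cd^2\sup_\Sigma|\Delta_\Sigma v|\leq Cd^3\sup_\Sigma|\nabla\Delta_\Sigma v|\leq CT^{-5/2}\leq C\epsilon^2\sqrt T.
\]

On $\{t\leq T/2\}$, the form $\epsilon^{-1}\ddbar\Psi_\epsilon$ is uniformly equivalent to $\omega_{TY}$ and differs from it by $O(\epsilon t^{3/2})$. Put $\Psi^\pm:=\Psi_\epsilon\pm\epsilon^2(C_2\sqrt T-C_1\Theta)$. By \eqref{eq:Theta} and \eqref{eq:approx},
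\[
\log\frac{(\ddbar\Psi^\pm)^2}{\omega_{TY}^2}-\Psi^\pm=\mp C_1\epsilon\Delta\Theta+O(\epsilon e^{-c\sqrt t})\mp C_2\epsilon^2\sqrt T+O_{C_1}(\epsilon^2\sqrt T).
\]
For $C_2\gg C_1\gg1$, the comparison principle gives $\Psi^-\leq\psi\leq\Psi^+$.
\end{proof}

Now put $\hat v:=(\psi-\Psi_\epsilon)/\epsilon=O(T^{-1})$ and work with $\omega_{TY}$. By (A) at the scale $t^{3/4}$, we have $|\nabla^2\hat v|\leq CT^{-1}t^{-3/2}$ on $\{t\leq T/4\}$. Expanding the equation then gives
\[
|\Delta\hat v|\leq C\big(\epsilon T^{-1}+\epsilon e^{-c\sqrt t}+T^{-2}t^{-3}\big)\leq C\epsilon\,\Delta(\Theta+\phi/T).
\]
Let $n_1$ be the largest integer with $2^{n_1}\leq T/4$, and fix a large $n_0$. For $n_0\leq n\leq n_1$, let $h_n$ be the harmonic function on $\{t\leq2^n\}$ with boundary values $\hat v$. The maximum principle gives $|\hat v-h_n|\leq C\epsilon2^{n/2}$ and $|h_{n_1}|\leq C/T\leq C\epsilon2^{n_1/2}$. By (B), on a fixed compact set,
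\[
|\nabla(h_{n+1}-h_n)|\leq C\epsilon2^{n/2}2^{-3n/4},\qquad|\nabla h_{n_1}|\leq C\epsilon.
\]
Summing over $n$ shows that $\hat v$ is within $O(\epsilon)$ of a constant of size $O(T^{-1})$ on this set. One more application of (A) gives $\epsilon^{-1}\ddbar\psi=\omega_{TY}+O(\epsilon)$ in $C^k_{loc}$. This proves part (2).

\section{The collapsed limit at a cusp singularity}\label{s:limit}

From now on $\sum1/p_j<1$ and $\lambda=1$. Put $\varphi:=\psi+4\log L$, so that
\begin{equation}\label{eq:MA2}
(\ddbar\varphi)^2=2L^{-4}e^\varphi\,\vol.
\end{equation}
Define $a_j:=-L^{-1}\log|z_j|^2\in(0,\infty]$ and
\[
m:=a_1+a_2+a_3,\qquad m_0:=1,\qquad m_j:=p_ja_j\quad(j=1,2,3).
\]
On $\cY_\sigma$ we have $\min a_j\leq1$. A \emph{sequence} will mean a sequence of points $x_i\in\cY_{\sigma_i}$ with $\sigma_i\to0$. If $a(x_i)\to a$, the equation $f=\sigma$ forces the smallest of $m,m_0,\dots,m_3$ to be attained at least twice at $a$.

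\subsection{A lower barrier}

Fix an integer $N>\max p_j$ with $|z|^N\leq C|df|$ near $0$. In the spirit of Carlson-Griffiths \cite{CG}, define
\[
q_j:=|z_j|^2+|z|^{2N},\qquad\varphi_-:=-\frac43\sum_j\log\Big(\frac{-\log q_j}L\Big),\qquad\beta:=\sum_j\frac{i\,dz_j\wedge d\bar z_j}{q_j}.
\]
Each $|{\log q_j}|$ is comparable to $|{\log|z|}|$, so $\varphi_-=-4\log\min a_j+O(1)\geq-C$.

\begin{lemma}\label{l:lower}
We have $\ddbar\varphi_-\geq cL^{-2}\beta$ and $\varphi\geq\varphi_--C$ on $\cY_\sigma$. Moreover, for each $A$,
\begin{equation}\label{eq:grad}
|\nabla\varphi|^2\leq C_A(\varphi-\min\varphi)\quad\text{on }\{\varphi\leq A\}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\log q_j$ is psh and less than $-1$,
\[
\ddbar\big(-\log(-\log q_j)\big)\geq\frac{\ddbar\log q_j+i\p\log q_j\wedge\bar\p\log q_j}{(\log q_j)^2}=\frac{\ddbar q_j}{q_j(\log q_j)^2}.
\]
Thus $\ddbar\varphi_-\geq c(\log|z|)^{-2}\beta\geq cL^{-2}\beta$. We claim that
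\begin{equation}\label{eq:beta}
\frac{\beta^2}{2\vol}=\frac{\sum_j|f_j|^2q_j}{q_1q_2q_3}\geq c.
\end{equation}
Suppose first that $|z_j|\geq|z|^N$ for all $j$, and put $Z:=|z_1z_2z_3|$. It suffices to find $j$ with $|z_jf_j|\geq Z/2$. If there is none, then $p_j|z_j|^{p_j}\geq Z/2$ for all $j$. This gives $Z\geq cZ^{\sum1/p_j}$, which is false for small $\rho$. Suppose next that $|z_1|<|z|^N$, say. Then $|z_2z_3|\leq|f_1|+p_1|z|^N$, so $q_2q_3\leq C|df|^2$. Also $q_1\leq2q_j$ for all $j$. This proves \eqref{eq:beta}.

It follows that $\varphi_--C$ is a subsolution of \eqref{eq:MA2}. It lies below $\varphi$ on $\p\cY_\sigma$, hence everywhere. Finally, $\varphi=4\log L+O(1)$ on a collar of $\p\cY_\sigma$ of definite width. So $\{\varphi\leq A\}$ stays at a definite distance from the boundary. As $\Delta\varphi=2$, \eqref{eq:grad} follows from (B), with $r^2$ a small multiple of the value of $\varphi-\min\varphi$.
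\end{proof}

\subsection{The tetrahedron and its three charts}

Consider the tetrahedron $\Pi:=\{m\leq m_k,\ 0\leq k\leq3\}\subset[0,1]^3$, which has a vertex at $0$. Put $\cB:=\p\Pi\setminus\{0\}$. Its faces are $F_k:=\cB\cap\{m=m_k\}$, and its compact edges are $\ell_j:=F_0\cap F_j\subset\{a_j=1/p_j\}$. For $j=1,2,3$ put $\cB_j:=\cB\setminus F_j$. These three sets cover $\cB$, because $m=\sum m_j/p_j$ implies
\begin{equation}\label{eq:cover}
\max_{1\leq j\leq3}(m_j-m)\geq cm.
\end{equation}

Let $\pi_j$ forget the coordinate $a_j$, and let $\cT_j$ be the interior of the triangle $\pi_j(\Pi)$. Then $\pi_j:\cB_j\to\cT_j$ is a homeomorphism, which we use as a chart. For example, $\cB_3$ and $F_3$ are the upper and lower graphs
\begin{equation}\label{eq:graphs}
a_3=\min(m_0,m_1,m_2)-a_1-a_2,\qquad a_3=\frac{a_1+a_2}{p_3-1}.
\end{equation}
In particular, $a_j$ is concave in the chart $\cB_j$. On each face the transition maps are affine with determinant $\pm1$. Let $\iota_j:F_j\to\overline{\cB}_j$ be the map with $\pi_j\iota_j=\pi_j$, the closure being taken in $\cB$. It is the identity on $\p F_j$.

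The charts have complex counterparts. Let $(a_1,a_2)$ range in a compact subset of $\cT_3$, and view $f=\sigma$ as an equation for $z_3$. By Rouch\'e's theorem it has $p_3-1$ large roots, for which $a$ is within $o(1)$ of the lower graph in \eqref{eq:graphs}, and one small root. For the small root, $a$ lies on or above the upper graph up to $o(1)$. It is within $o(1)$ of that graph over the open faces. We call the graph of the small root the \emph{sheet} of $\cB_3$. On it, $z_1,z_2$ are coordinates and
\begin{equation}\label{eq:sheet}
\Omega=(1+o(1))\,d\log z_1\wedge d\log z_2.
\end{equation}
The other two sheets are defined likewise. If $a(x_i)\to a\in\cB_j$, then $x_i$ eventually lies on the sheet of $\cB_j$.

\begin{definition}
Let $\cS$ be the set of continuous functions on $\cB$ which are subsolutions in each of the three charts. Put $u:=\sup\{v:v\in\cS\}$.
\end{definition}

\begin{lemma}\label{l:u}
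The function $u$ belongs to $\cS$ and satisfies $u=-4\log|a|+O(1)$. On the open faces it is a smooth solution of $\det D^2u=e^u$. If $a(x_i)\to a\in\cB$, then $\limsup\varphi(x_i)\leq u(a)$.
\end{lemma}

\begin{proof}
The function $\sum_{k=1}^2\log\big(\frac{\pi^2}{2d^2}\sec^2\frac{\pi b_k}{2d}\big)$ solves the equation on the square $\{|b_k|<d\}$ and is infinite on its boundary. Hence any subsolution on this square is at most $-4\log d+C$ at the center. By \eqref{eq:cover}, every element of $\cS$ is at most $-4\log|a|+C$.

For $b\in\cT_j$, let $v_{\sigma,j}(b)$ be the maximum of $\varphi$ on the torus over $b$ in the sheet of $\cB_j$. Since $\varphi$ is psh, $v_{\sigma,j}$ is convex. A smooth function touching $v_{\sigma,j}$ from above pulls back to one touching $\varphi$ from above. So \eqref{eq:MA2} and \eqref{eq:sheet} give $\det D^2v_{\sigma,j}\geq(1-o(1))e^{v_{\sigma,j}}$ almost everywhere. By the first paragraph and Lemma \ref{l:lower}, these functions are locally uniformly bounded. Thus any sequence $\sigma_i\to0$ has a subsequence along which they converge locally uniformly to subsolutions $v_j$.

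Along this subsequence, $a(x_i)\to a\in\cB_j$ implies $\limsup\varphi(x_i)\leq v_j(a)$. Apply this to maximum points of the tori in another sheet. We get $v_k\leq v_j$ on each open face in $\cB_j\cap\cB_k$. By symmetry and continuity, the $v_j$ patch to some $v\in\cS$, and $v\geq-4\log|a|-C$. This proves the bounds for $u$ and the last claim. By (E), $u\in\cS$. Lifting on a disk in an open face preserves $\cS$, so $u$ is a solution there.
\end{proof}

We will use an elementary criterion:
\begin{itemize}
\item[$(*)$] A continuous function on a chart is convex if it is convex on each face and has a local supporting plane at each point of the open edges.
\end{itemize}

\subsection{Reflection and monotonicity}

To turn $u$ into a psh function, we need to extend it to a convex function on $(0,\infty)^3$ that is nonincreasing in each variable.

\begin{lemma}\label{l:reflect}
We have $u\circ\iota_j\leq u$ on $F_j$.
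\end{lemma}

\begin{proof}
Take $j=1$. Define $v:=\max(u,u\circ\iota_1)$ on $F_1$ and $v:=u$ elsewhere. This function is continuous. On $F_1$, the function $u\circ\iota_1$ is a subsolution in the coordinates $(a_2,a_3)$. Since $a_2+a_3=(p_1-1)a_1$ on $F_1$, passing to the chart $\cB_2$ or $\cB_3$ multiplies its Hessian determinant by $(p_1-1)^2\geq1$. So $v$ is a subsolution on $F_1$ in these charts. We have $v\geq u$ with equality on all edges, so $(*)$ shows that $v\in\cS$. Hence $v=u$.
\end{proof}

For $a\in(0,\infty]^3$ define
\[
U_j(a):=\min\{u(a'):a'\in\cB,\ a'_k\leq a_k\text{ for }k\neq j\},\qquad U:=\max(U_1,U_2,U_3).
\]
By Lemma \ref{l:reflect}, the minimum may be taken over $\overline\cB_j$, where $u$ is a convex function of $\pi_ja'$. Hence $U$ is convex and nonincreasing in each variable. It is independent of $a_k$ for $a_k\geq1$. Thus $U(a)$ is a continuous psh function on $\cY_\sigma$. Also $U\leq\varphi_-+C$, by Lemma \ref{l:u}.

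\begin{lemma}\label{l:U}
We have $U=u$ on $\cB$.
\end{lemma}

\begin{proof}
Clearly $U\leq u$. If both partial derivatives of $u$ at $a$ are nonpositive in the chart $\cB_j$, then $U_j(a)=u(a)$ by convexity. By continuity it suffices to find such a chart for each $a$ in an open face.

On $F_0$ we have $\sum da_j=0$. So we can write $du=-\sum\alpha_jda_j$ with $\min\alpha_j=0$, and a chart with $\alpha_j=0$ works.

For $a$ in the interior of $F_1$, write $du=-\alpha_2da_2-\alpha_3da_3$. By symmetry assume $\alpha_2\geq\alpha_3$. In the chart $\cB_3$,
\[
du=-(p_1-1)\alpha_3\,da_1-(\alpha_2-\alpha_3)\,da_2.
\]
It remains to show that $\p_1u(a)\leq0$. Starting at $a$, increase $a_1$ with $a_2$ fixed. While we stay in $F_1$, the coordinate $a_3$ increases, and $m_3-m$ changes at the rate $p_3(p_1-1)-p_1\geq0$. So we leave $F_1$ at a point of $\cB_3$, after which $a_3$ decreases. Therefore, for $a'$ on this line just before the exit point, $\iota_1(a')$ lies further along the same line. Since $u(\iota_1(a'))\leq u(a')$, convexity gives $\p_1u(a)\leq0$. The faces $F_2,F_3$ are treated in the same way.
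\end{proof}

By strict convexity, $u|_{\ell_j}$ has a unique minimum point $P_j$. We allow it to be an endpoint of $\ell_j$. Inequalities between points of $(0,\infty]^3$ are meant componentwise.

\begin{lemma}\label{l:P}
If $a\in(0,\infty]^3$ and $a_j\leq1/p_j$, then $U(a)\geq u(P_j)$. Equality implies $a\geq P_j$.
\end{lemma}

\begin{proof}
Take $j=1$. By the definition of $U_2$ and $U_3$, it suffices to show that $P_1$ is the only minimum point of $u$ on $\cB\cap\{a_1\leq1/p_1\}$. The vertices of $\Pi\cap\{a_1\leq1/p_1\}$ are $0$, the ends of $\ell_1$, and a point $\leq(1/p_1,1/p_2,1/p_3)$. Each of them is $\leq$ some point of $\ell_1$. The same then holds for every point of this polytope. By Lemma \ref{l:U} and the monotonicity of $U$, $P_1$ is a minimum point. A second minimum point would lie together with $P_1$ in $\overline\cB_2$ or $\overline\cB_3$. Then $u$ would be constant on the segment joining them in that chart, contrary to strict convexity.
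\end{proof}

\subsection{Convergence of the potentials}

\begin{proposition}\label{p:conv}
Let $a(x_i)\to a\in(0,\infty]^3$.
\begin{enumerate}
\item We have $\liminf\varphi(x_i)\geq U(a)$. In particular, $\varphi(x_i)\to u(a)$ if $a\in\cB$.
\item If $a'\in\ell_j$ and $\pi_ja\geq\pi_ja'$, then $\limsup\varphi(x_i)\leq u(a')$.
\end{enumerate}
Over each open face in $\cB_j$, $\varphi\to u$ locally smoothly in the coordinates $L^{-1}\log z_k$, $k\neq j$.
\end{proposition}

\begin{proof}
(1) The function $U(a)$ is almost a subsolution over the open faces. We add small terms to correct it elsewhere. Fix a small $\theta>0$. Further small constants $\delta,\tau,\eta$ will be chosen in this order. The function
\[
h:=\tau\log\sum_{k=0}^3e^{-m_k/\tau}
\]
is continuous and psh, and $|h|\leq2$. Where $z_1z_2z_3\neq0$, it satisfies
\begin{equation}\label{eq:h}
\ddbar h=\frac1\tau\sum_{j<k}e^{-(m_j+m_k+2h)/\tau}\,i\p(m_j-m_k)\wedge\bar\p(m_j-m_k).
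\end{equation}

The set $K_k:=\{a\in F_k:\min a_j\geq\delta,\ m_l\geq m+\tau\text{ for }l\neq k\}$ is compact in the open face. Choose a cutoff $\chi_k$, compactly supported in that open face and equal to $1$ near $K_k$. Choose a chart $\cB_j$ containing the open face. For small $\eta$, the function $u+\eta(2\chi_k-1)$ is convex on the face. On the sheet over a neighborhood of ${\rm supp}\,\chi_k$ we have $U(a)=u(\pi_ja)+o(1)$. There, replace $U(a)$ by its maximum with $(u+\eta(2\chi_k-1))(\pi_ja)$. Doing this for all $k$ gives a continuous psh function $\tilde U$ on $\cY_\sigma$ with $U\leq\tilde U\leq U+2\eta$. It equals $u(\pi_ja)+\eta$ over a neighborhood of $K_k$. Put
\[
\Xi:=(1-2\theta)\tilde U+\theta(\varphi_-+h).
\]
We claim that $\limsup_{\sigma\to0}\max(\Xi-\varphi)\leq C\theta$ if $\eta\leq\theta$, with $C$ independent of $\theta$. Letting $\theta\to0$ then proves (1).

Consider a sequence of maximum points of $\Xi-\varphi$ at which it is positive. By Lemma \ref{l:lower}, $\Xi-\varphi\leq C-\theta\varphi_-$. So there is $\delta=\delta(\theta)$ such that $\min a_j\geq\delta$ at these points. In particular they are interior points, and $\varphi<\Xi\leq C_\theta$ there, with $C_\theta$ independent of $\tau$. Since the summands of $\Xi$ are psh, $\ddbar\varphi$ dominates the Hessian of any partial sum that is smooth near the point. Pass to a subsequence along which the points have $a$-coordinates tending to some $b$. There are three cases.

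\emph{Case 1: $b\notin\cB$.} Then $\min m_k<m$ at $b$. This minimum is attained twice, so we may assume that it equals $m_1$. Thus $|f_1|\geq|z_1|^{p_1-1}$ along the sequence. The number $(p_1-1)b_1$ is smaller than both $b_2+b_3$ and $N\min b_j$. Hence $|f_1|^2/(q_2q_3)\to\infty$. By \eqref{eq:beta} and $\ddbar\varphi\geq c\theta L^{-2}\beta$, we get $e^\varphi\to\infty$, a contradiction.

\emph{Case 2: $b\in\cB\setminus\bigcup K_k$.} Then $m_j,m_k<m+\tau$ at $b$ for two indices $j\neq k$. If $\tau\ll\delta$, then \eqref{eq:cover} gives $l\in\{1,2,3\}\setminus\{j,k\}$ with $b\in\cB_l$. Say $l=3$. Since $\max b_n<N\min b_n$, we have $\beta\geq c\sum_{n=1}^2i\,d\log z_n\wedge d\log\bar z_n$ along the sequence. The form $L\p(m_j-m_k)$ is a nonzero integer combination of $d\log z_1$ and $d\log z_2$. Its exponential weight in \eqref{eq:h} is bounded below independently of $\tau$. From $\ddbar\varphi\geq\theta\ddbar(\varphi_-+h)$ and \eqref{eq:sheet} we get $e^\varphi\geq c\theta^2/\tau$. For small $\tau$ this contradicts $\varphi\leq C_\theta$.

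\emph{Case 3: $b\in K_k$.} Now $\ddbar\varphi\geq(1-2\theta)\ddbar\tilde U$ gives $\varphi\geq u(b)+2\log(1-2\theta)-o(1)$. On the other hand, $u(b)\geq-C$ and $\varphi_-\leq u(b)+C$, so $\Xi\leq u(b)+C\theta+o(1)$. This proves the claim.

(2) Choose $b\in\cT_j$ close to $\pi_ja'$, strictly smaller in both coordinates, and not under an edge. Over the bidisk $\{|z_k|\leq|\sigma|^{b_k},\ k\neq j\}$, the surface $\cY_\sigma$ is a finite branched cover. The maximum of $\varphi$ over the fibers is psh, so it is largest on the distinguished boundary. By Lemma \ref{l:u}, up to $o(1)$ it is at most the larger value of $u$ at the two points of $\cB$ over $b$. Both points tend to $a'$ as $b\to\pi_ja'$.

The last statement follows from (1), \eqref{eq:sheet} and (A).
\end{proof}

\subsection{The three singular points do not collide}

\begin{proposition}\label{p:distinct}
The points $P_1,P_2,P_3$ are distinct.
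\end{proposition}

\begin{proof}
Suppose that $P_1=P_2$. This point is the vertex $V=F_0\cap F_1\cap F_2\in\cB_3$. During this proof we translate the coordinates $a$ so that $V=0$.

\emph{Step 1: $V$ is the minimum point of $u$.} By Lemma \ref{l:P}, $V$ minimizes $u$ on $\{a_1\leq0\}$ and on $\{a_2\leq0\}$. So in the chart $\cB_3$, $u$ has subgradients $(-\alpha_1,0)$ and $(0,-\alpha_2)$ at $V$, with $\alpha_1,\alpha_2\geq0$. If one of them vanishes, Lemma \ref{l:reflect} finishes this step. Otherwise put
\[
l:=u(V)-\tfrac12(\alpha_1a_1+\alpha_2a_2),\qquad s:=\alpha_1a_1-\alpha_2a_2,\qquad s':=a_1+a_2.
\]
Then $u\geq l+|s|/2$, so $|s|\leq2h$ on $S_h:=\{u\leq l+h\}$. By strict convexity, $d:=\sqrt h+\max_{S_h}|s'|$ tends to $0$ with $h$. For a small fixed $\eta>0$, consider
\[
Q:=l+\frac h2+\eta h\Big(\frac{s^2}{h^2}+\frac{s'^2}{d^2}\Big).
\]
On $S_h$ we have $Q<l+h$, and both partial derivatives of $Q$ are negative. Since $a_j$ is concave in $\cB_j$, it follows that $Q$ is locally convex on $S_h$ in all three charts. Also $\det D^2Q=c\eta^2/d^2\to\infty$. So for small $h$, replacing $u$ by $\max(u,Q)$ on $S_h$ gives an element of $\cS$. It exceeds $u$ at $V$, a contradiction.

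\emph{Step 2: an affine structure around $V$.} Put $t:=u-u(V)$ and $\mathcal N:=\{0<t<t_0\}$, a small punctured disk. Give $\mathcal N$ an affine structure by using $\cB_3$ across $F_1\cap F_2$, $\cB_2$ across $\ell_1$, and $\cB_1$ across $\ell_2$.

Lifting $u$ on a small disk in any of these charts preserves $\cS$. This is clear across $F_1\cap F_2$. Let $v$ be the lift in $\cB_2$ on a small disk centered on the open edge $\ell_1$. Along $\ell_1$, $v$ is convex and equals $u$ near $V$. So it increases away from $V$, that is, as $a_3$ decreases. A supporting plane $l(a_1,a_3)$ at a point of the edge is therefore nonincreasing in $a_3$, and hence convex in $\cB_3$. By $(*)$, $v\in\cS$. The edge $\ell_2$ is symmetric. Thus $u$ is a smooth solution of $\det D^2u=e^u$ on $\mathcal N$.

Continue the functions $a_1,a_2$ once around $V$, using in turn
\[
a_3=(p_1-1)a_1-a_2\ \text{ on }F_1,\quad a_2=-a_1-a_3\ \text{ on }F_0,\quad a_1=(p_2-1)a_2-a_3\ \text{ on }F_2.
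\]
The monodromy is $\left(\begin{smallmatrix}1-p_1p_2&p_2\\-p_1&1\end{smallmatrix}\right)$. It has determinant $1$ and trace $2-p_1p_2\leq-4$. So there are multivalued unimodular linear coordinates $\xi_1,\xi_2$ which it multiplies by real numbers $\mu,\mu^{-1}$, with $|\mu|>1$.

\emph{Step 3: this monodromy is impossible.} Give $\mathcal N$ the metric $D^2u$ and the associated complex structure. Its area form is comparable to Lebesgue measure. Lemma \ref{l:lower} and Proposition \ref{p:conv} give $\liminf\min\varphi\geq u(V)$. So \eqref{eq:grad} passes to the limit on the open faces and gives $|du|^2\leq Ct$ on $\mathcal N$. Since $\det D^2u\geq c$ in $\cB_3$, the section $\{t<h\}$ has area at most $Ch$. Let $\chi_n$ be $0$ for $t\leq e^{-2n}$, $1$ for $t\geq e^{-n}$, and linear in $\log t$ in between. Then
\begin{equation}\label{eq:parabolic}
\|du\|_{L^2}<\infty,\qquad\|d\chi_n\|_{L^2}^2\leq C/n.
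\end{equation}

Let $\p_1,\p_2$ denote derivatives in $\xi_1,\xi_2$. The forms $d\xi_1+ie^{-u/2}d(\p_2u)$ and $d\xi_2-ie^{-u/2}d(\p_1u)$ are of type $(1,0)$. This is immediate where $D^2u$ is diagonal, and the pair is ${\rm SL}(2,\R)$-equivariant. Put
\[
Z_1:=\xi_1+ie^{-u/2}\p_2u,\qquad Z_2:=\xi_2-ie^{-u/2}\p_1u.
\]
Then $|\bar\p Z_k|\leq C|Z_k||du|$. Since $u$ is convex along rays from $V$,
\[
{\rm Im}(Z_1\overline Z_2)=e^{-u/2}(\xi_1\p_1u+\xi_2\p_2u)>0.
\]
So $\log(Z_1/Z_2)=\varrho+i\vartheta$ with $\vartheta\in(0,\pi)$ single valued. The closed form $d\varrho$ has period $\log\mu^2\neq0$, and $|d\vartheta-*d\varrho|\leq C|du|$. For a compactly supported $\chi$, integration by parts gives
\[
\int\chi^2|d\varrho|^2\leq\Big|\int\chi^2d\varrho\wedge d\vartheta\Big|+C\int\chi^2|d\varrho||du|\leq C\|\chi\,d\varrho\|_{L^2}\big(\|d\chi\|_{L^2}+\|\chi\,du\|_{L^2}\big).
\]
Take $\chi$ to be $\chi_n$ times a fixed outer cutoff. By \eqref{eq:parabolic}, $d\varrho\in L^2$ near $V$. But then $\log\mu^2=|\int d\chi_n\wedge d\varrho|\to0$, a contradiction.
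\end{proof}

\section{Taub-NUT bubbles and proof of the Main Theorem}\label{s:nuts}

By symmetry we work with $j=1$. Write $P_1=(1/p_1,a_2^*,a_3^*)$ and $u_*:=u(P_1)$.

\subsection{Locating metric balls}

Call a sequence $x_i$ \emph{central} if $a_1(x_i)\to1/p_1$ and $\liminf a_k(x_i)\geq a_k^*$ for $k=2,3$. Points on the $z_1$-axis form central sequences.

\begin{lemma}\label{l:central}
\begin{enumerate}
\item If $x_i$ is central, then $\varphi(x_i)\to u_*$.
\item If $\limsup a_1(x_i)\leq1/p_1$ and $\limsup\varphi(x_i)\leq u_*$, then $x_i$ is central.
\item If $x_i$ is central and ${\rm dist}_{\omega_{\sigma_i}}(x_i,x_i')\to0$, then $x_i'$ is central.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{l:lower}, an upper bound for $\varphi$ keeps $a$ in a compact subset of $(0,\infty]^3$. So (1) and (2) follow from Proposition \ref{p:conv} and Lemma \ref{l:P}.

For (3), choose $d_i\to0$ with $d_i>{\rm dist}(x_i,x_i')$. By \eqref{eq:grad}, $\varphi\to u_*$ uniformly on $B(x_i,\sqrt{d_i})$. We may assume that $a(x_i')\to a$.

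Suppose that $a_2<a_2^*$. The functions $a_1,a_2$ are positive and superharmonic. Their infima over $B(x_i,r)$ are monotone in $r$, and bounded for $r\geq d_i$. By the pigeonhole principle, there is $r_i\in[d_i,\sqrt{d_i}/4]$ such that both infima change by $o(1)$ between the radii $r_i$ and $4r_i$. By (C), each function is within $o(1)$ of its infimum on all but an $o(1)$ fraction of $B(x_i,r_i)$. So there are points $x_i''\in B(x_i,r_i)$ with
\[
a_1(x_i'')\leq a_1(x_i)+o(1),\qquad a_2(x_i'')\leq a_2(x_i')+o(1).
\]
This contradicts (2). Hence $a_2\geq a_2^*$, and likewise $a_3\geq a_3^*$.

By (2), it remains to exclude $a_1>1/p_1$. In that case $m,m_1>1$ and $m_2,m_3\geq1$ at $a$. The minimum $m_0=1$ is attained twice, so we may assume that $m_2=1$. Then $a_2^*=1/p_2$, so $P_1$ is the common endpoint of $\ell_1$ and $\ell_2$. By Proposition \ref{p:distinct}, $u(a')<u_*$ for $a'\in\ell_2\setminus\{P_1\}$ close to $P_1$. Such points satisfy $\pi_2a'\leq\pi_2a$. Proposition \ref{p:conv}(2) now gives $\limsup\varphi(x_i')<u_*$, a contradiction.
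\end{proof}

\subsection{A circle symmetry}

There are pairs $(b_2,b_3)$ arbitrarily close to $(a_2^*,a_3^*)$ with
\begin{equation}\label{eq:admissible}
b_k<a_k^*,\qquad(p_2-1)b_2>b_3+1/p_1,\qquad(p_3-1)b_3>b_2+1/p_1.
\end{equation}
Indeed, at $(a_2^*,a_3^*)$ the last two inequalities hold weakly, and at least one is strict. If, say, the former is an equality, decrease $b_3$ slightly and $b_2$ by much less.

Fix such a pair. Consider the region $|z_k|<|\sigma|^{b_k}$ ($k=2,3$), with $|a_1-1/p_1|$ less than a small constant. There $g:=z_2^{p_2-2}z_3^{p_3-2}/z_1^2$ is $O(e^{-cL})$. Let $\kappa=1+O(g)$ solve $\kappa=1+g\kappa^2$, and put
\[
\zeta_2:=z_2+\kappa z_3^{p_3-1}/z_1,\qquad\zeta_3:=z_3/\kappa+z_2^{p_2-1}/z_1.
\]
Multiplying out gives
\begin{equation}\label{eq:conic}
f=z_1^{p_1}+z_1\zeta_2\zeta_3.
\end{equation}
After rescaling the bidisk to unit size, \eqref{eq:admissible} shows that $(z_2,z_3)\mapsto(\zeta_2,\zeta_3)$ is $O(e^{-cL})$-close to the identity. So it is injective on the half bidisk, its image covers the quarter bidisk, and its Jacobian is $1+O(e^{-cL})$. For small $\delta>0$ we can therefore define
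\[
W_\delta:=\{|a_1-1/p_1|<\delta,\ |\zeta_k|<|\sigma|^{a_k^*-\delta}\ (k=2,3)\}\subset\cY_\sigma.
\]
Letting $(b_2,b_3)$ approach $(a_2^*,a_3^*)$ shows that a sequence is central if and only if it eventually lies in each $W_\delta$. Arguing by contradiction, we can restate Lemma \ref{l:central} as follows, for all sufficiently small $\sigma$.
\begin{itemize}
\item[(W1)] For each $\eta$ there is $\delta$ such that $|\varphi-u_*|\leq\eta$ on $W_\delta$.
\item[(W2)] For each $\delta$ there is $\eta$ such that $\varphi\geq u_*+3\eta$ on $\{|a_1-1/p_1|<\eta\}\setminus W_\delta$.
\item[(W3)] For each $\delta$ there are $\delta',r$ such that $W_\delta$ contains the metric $r$-neighborhood of $W_{\delta'}$.
\end{itemize}

The circle acts on $W_\delta$ by $(e^{i\theta}\zeta_2,e^{-i\theta}\zeta_3)$. It preserves the residue form $\Omega_0=d\log z_1\wedge d\log\zeta_2$ of \eqref{eq:conic}, and $\Omega/\Omega_0=1+O(e^{-cL})$. The function $\tilde\psi:=\psi+\log|\Omega/\Omega_0|^2$ is a potential of $\omega_\sigma$, and it solves
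\begin{equation}\label{eq:MA3}
(\ddbar\tilde\psi)^2=2e^{\tilde\psi}\,\Omega_0\wedge\overline\Omega_0.
\end{equation}

\begin{lemma}\label{l:circle}
For small $\delta$ there is a smooth circle invariant solution $\psi'$ of \eqref{eq:MA3} on $W_\delta$ with $|\psi'-\tilde\psi|\leq e^{-cL}$.
\end{lemma}

\begin{proof}
We shrink $\delta$ finitely many times, using (W3). The positive harmonic function $-\log|z_1|$ is $O(L)$, so $|d\log z_1|\leq CL$ by (B). The vector field $\xi:=\zeta_2\p_{\zeta_2}-\zeta_3\p_{\zeta_3}$ satisfies $\xi\lrcorner\,\Omega_0=-d\log z_1$. Hence
\[
|\xi|^2=e^{\tilde\psi}|d\log z_1|^2\leq CL^{-2},
\]
and the orbits have length at most $C/L$.

Let $\nu$ be the derivative of $\tilde\psi$ along the action. It is bounded, by \eqref{eq:grad} and (B). It vanishes somewhere on each orbit. Differentiating \eqref{eq:MA3} gives $\Delta\nu=\nu$. So (B) yields, for a large constant $C'$,
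\[
\sup_{B(x,r)}|\nu|\leq\frac CL\sup_{B(x,r+C/L)}|\nabla\nu|\leq\frac12\sup_{B(x,r+C'/L)}|\nu|.
\]
Iterating $cL$ times gives $|\nu|\leq e^{-cL}$. Thus $\tilde\psi$ is $O(e^{-cL})$-close to its circle average. This average is a smooth subsolution of \eqref{eq:MA3}, because $\log\det$ is concave. Apply (D) on a smoothly bounded invariant domain between $W_{\delta/2}$ and $W_\delta$. By the comparison principle, the solution $\psi'$ is invariant and $O(e^{-cL})$-close to $\tilde\psi$.
\end{proof}

\subsection{Gibbons-Hawking coordinates}

Let $x\in\cY_\sigma$ lie on the $z_1$-axis. Put
\[
\gamma:=2e^{\psi'(x)/2}=(2e^{u_*/2}+o(1))L^{-2},\qquad\phi:=\frac{\psi'-\psi'(x)}\gamma,\qquad E:=e^{\gamma\phi}.
\]
By (W1), we may fix $\delta$ so that $|E-1|$ is smaller than any given absolute constant on $W_\delta$. In the variables $w:=\log(z_1/z_1(x))$ and $s:=\log|\zeta_2|^2$, equation \eqref{eq:MA3} reads
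\begin{equation}\label{eq:MA4}
\phi_{ss}\phi_{w\bar w}-|\phi_{sw}|^2=E/4.
\end{equation}
Pass to the cover on which $w$ is single valued, and define $y\in\R^3$ by $y_1+iy_2:=w$ and $y_3:=\xi\phi=\phi_s$. On each curve $\{w=const\}$, the moment map $y_3$ is strictly monotone across the orbits. So $y$ identifies the orbit space with a subset of $\R^3$. The fixed points $\zeta_2=\zeta_3=0$ correspond to $n_k:=(0,2\pi k/p_1,0)$, $k\in\mathbb Z$. Elsewhere $y$ is a submersion.

The image of $y$ contains the ball $B_{r_0}=B_{r_0}(0)$ with $r_0=cL$. To see this, take $\eta$ from (W2) for $W_{\delta/2}$, and let $|a_1-1/p_1|$ be less than a small constant. By \eqref{eq:conic} and (W1), $\varphi\leq u_*+\eta$ on the orbit $|\zeta_2|=|\sigma|^{a_2^*}$. By (W2), $\varphi\geq u_*+3\eta$ on the orbit $|\zeta_2|=|\sigma|^{a_2^*-\delta/2}$. Convexity in $s$ gives $\gamma y_3\geq\eta/L$ on the second orbit. Exchanging $\zeta_2$ and $\zeta_3$ gives an orbit with $\gamma y_3\leq-\eta/L$.

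Introduce the Legendre transform $\Gamma(y):=y_3s-\phi$. Numerical subscripts on $\Gamma$, $\phi$ and $v$ will denote $y$-derivatives. Then $\Gamma_3=s$ and $H:=\Gamma_{33}=1/\phi_{ss}$. From \eqref{eq:MA4} and $\phi=y_3\Gamma_3-\Gamma$ we get
\begin{equation}\label{eq:GH}
\Gamma_{11}+\Gamma_{22}+E\Gamma_{33}=0,\qquad\phi_{11}+\phi_{22}+(E\phi_3)_3=2EH.
\end{equation}
The second equation holds away from the points $n_k$. The first holds away from the rays $\{\zeta_2=0\}$, which run from the $n_k$ in the negative $y_3$-direction.

We compare $\Gamma$ with the corresponding function for the Ooguri-Vafa metric. Put
\[
\Gamma^*(y):=y_3\log\frac{y_3+|y|}{r_0}-|y|,\quad\Gamma^{OV}:=\sum_{|n_k|<2r_0}\Gamma^*(y-n_k),\quad H^{OV}:=\sum_{|n_k|<2r_0}\frac1{|y-n_k|}.
\]
Away from the rays, $\Gamma^{OV}$ is harmonic and $\Gamma^{OV}_{33}=H^{OV}$. Set $\Lambda:=\frac{p_1}\pi\log L$. Let $\|\cdot\|_r$ denote the root mean square over $B_r\subset\R^3$.

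\begin{proposition}\label{p:OV}
For some $\alpha>0$ we have $|E-1|\leq C(|y|/r_0)^\alpha$ on $B_{r_0/4}$. The function $v:=\Gamma-\Gamma^{OV}$ satisfies $\|D^2v\|_r\leq C$ for $\Lambda^{-1}\leq r\leq r_0/4$.
\end{proposition}

\begin{proof}
Away from the rays,
\begin{equation}\label{eq:v}
v_{11}+v_{22}+v_{33}=(1-E)H=(1-E)(H^{OV}+v_{33}).
\end{equation}
We first check, for fixed $\sigma$, that the singularities are removable. Let $w_k$ be the value of $w$ at $n_k$. Near an open ray, $s$ and $\log(y_3+|y-n_k|)$ both differ from $\log|w-w_k|^2$ by smooth functions. So $v$ is smooth there. Near a fixed point, $\zeta=(\zeta_2,\zeta_3)$ is a coordinate system and $w-w_k$ is a unit times $\zeta_2\zeta_3$. Invariance gives $y_3=A_2|\zeta_2|^2-A_3|\zeta_3|^2+O(|\zeta|^4)$ with $A_2,A_3>0$. Thus $|y-n_k|$, $|\zeta|^2$ and $H^{-1}=\xi\bar\xi\phi$ are comparable. Treating $y_3\geq0$ and $y_3\leq0$ separately, we find that $|\zeta_2|^2$ is comparable to $y_3+|y-n_k|$. Hence $v$ is locally bounded and $H\in L^2_{loc}$. Isolated points are removable for bounded solutions. So $v\in W^{2,2}_{loc}(B_{r_0})$, and the second equation in \eqref{eq:GH} holds weakly on $B_{r_0}$.

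We turn to uniform estimates. Summing $\||y-n_k|^{-1}\|_r\leq C/(r+|n_k|)$ gives
\begin{equation}\label{eq:HOV}
\|H^{OV}\|_r\leq C\log(4r_0/r)\qquad(\Lambda^{-1}\leq r\leq r_0).
\end{equation}
By \eqref{eq:conic}, $0\geq s\geq-L+\log|1-e^{p_1w}|^2$, so $\|s\|_{r_0}\leq CL$. Also $|\phi|\leq CL^2$. Thus $\|\Gamma\|_{r_0}\leq Cr_0^2$. The same bound holds for $\Gamma^{OV}$, which has $O(r_0)$ terms of norm $O(r_0)$. Since $|E-1|$ is small, the interior $W^{2,2}$ estimate for \eqref{eq:v} gives
\[
\|D^2v\|_{r_0/2}+\|H\|_{r_0/2}\leq C.
\]

Rescale $B_{r_0/2}$ to the unit ball. By \eqref{eq:GH} and $\gamma r_0^2\leq C$, the bounded function $\log E=\gamma\phi$ then solves a uniformly elliptic equation in divergence form, with right-hand side bounded in $L^2$. The dimension is three, so the De Giorgi-Nash-Moser estimate applies. As $E(0)=1$, it gives the first claim.

Now iterate in the manner of Campanato. Put $\rho_n:=\theta^nr_0/4$ for a small fixed $\theta$, and $N_n:=\|D^2v\|_{\rho_n}$. Let $\mathcal E_n$ be the norm $\|\cdot\|_{\rho_n}$ of $D^2v$ minus its mean over $B_{\rho_n}$. On $B_{\rho_n}$, split $v$ into the Newtonian potential of the right-hand side of \eqref{eq:v} and a harmonic function. The first claim and \eqref{eq:HOV} give, as long as $\rho_n\geq\Lambda^{-1}$,
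\[
\mathcal E_{n+1}\leq\tfrac12\mathcal E_n+C\theta^{n\alpha}(N_n+n+1),\qquad N_{n+1}\leq N_n+C_1\mathcal E_n.
\]
So $J_n:=N_n+2C_1\mathcal E_n$ satisfies $J_{n+1}\leq J_n+C\theta^{n\alpha}(J_n+n+1)$. It is therefore bounded.
\end{proof}

\subsection{Proof of the Main Theorem}

Part (2) was proved in Section \ref{s:elliptic}.

\begin{proof}[Proof of part \textup{(1)}]
Put $\hat y:=\Lambda y$, and let $\hat y$ range in a large fixed ball. By Proposition \ref{p:OV} and the embedding $W^{2,2}\subset C^0$, $v$ is within $O(\Lambda^{-2})$ of an affine function there.

Next, expand the terms of $\Gamma^{OV}$ with $k\neq0$ at $y=0$. The quadratic part of $\Gamma^*(y-n_k)$ is $(y_3^2-y_1^2\mp2y_2y_3)/(2|n_k|)$, according to the sign of $k$. Its third derivatives are $O(|n_k|^{-2})$. The mixed terms cancel in pairs, and $\sum_{0<|n_k|<2r_0}|n_k|^{-1}=\Lambda+O(1)$. Therefore
\[
\Lambda\Gamma=\Gamma_{TN}(\hat y)+b\hat y_3+l(\hat y_1,\hat y_2)+O(\Lambda^{-1}),
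\]
with a constant $b$ and an affine function $l$, both depending on $\sigma$.

Define $\zeta:=e^{-b/2}\zeta_2$, and define $\zeta'$ by $\zeta\zeta'=\Lambda w$. By \eqref{eq:conic}, $\zeta'$ is a unit times $\zeta_3$ for small $w$. So $(\zeta,\zeta')$ are holomorphic coordinates centered at $x$. Let $\Phi$ be the inverse of this coordinate map. Undo the Legendre transform and use \eqref{eq:TN}. Since $\p_3^2\Gamma_{TN}\geq1$, the maximum over $\hat y_3$ is attained in a fixed bounded range when $(\zeta,\zeta')\in B_{2R}(0)$. It follows that $\Phi$ is defined on $B_{2R}(0)$, and that
\[
\Lambda\phi+l=\phi_{TN}+O(\Lambda^{-1})
\]
there. This holds first for $\zeta\zeta'\neq0$, and then everywhere by continuity.

Put $\epsilon:=\gamma/\Lambda$ and $\hat v:=\epsilon^{-1}(\tilde\psi-\psi'(x))+l-\phi_{TN}$. By Lemma \ref{l:circle}, $\hat v=O(\Lambda^{-1})$. The function $l$ is pluriharmonic, so $\epsilon^{-1}\Phi^*\omega_\sigma=\omega_{TN}+\ddbar\hat v$. Since $\Lambda\Omega_0=d\zeta'\wedge d\zeta$, equation \eqref{eq:MA3} becomes
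\[
(\omega_{TN}+\ddbar\hat v)^2=e^{\epsilon\hat v+g}\omega_{TN}^2,\qquad g:=\epsilon(\phi_{TN}-l).
\]
By Proposition \ref{p:OV}, $g=\log E+O(\epsilon)=O(L^{-\alpha})$. As $l$ is affine, the same bound holds in every $C^k$. Now (A) gives $\|\hat v\|_{C^{k+2}(B_R)}=O(1/\log L)$. Finally,
\[
\epsilon=\frac{2\pi e^{u(P_1)/2}+o(1)}{p_1L^2\log L},
\]
and $u$ depends only on $(p_1,p_2,p_3)$.
\end{proof}

\begin{proof}[Proof of part \textup{(3)}]
Consider first a cusp singularity. The images of the maps $\Phi$ for one axis are disjoint, because $|w-w_k|=O(\Lambda^{-1})$ on them. For different axes, the sets $W_\delta$ are disjoint when $\delta$ and $\sigma$ are small. Indeed, a sequence that is central for two indices $j,k$ would force $P_j$ and $P_k$ to equal the vertex $\ell_j\cap\ell_k$, contrary to Proposition \ref{p:distinct}.

The remaining argument is the count used in \cite{FHJ}, and it applies to both types of singular point. Let $\cY_\sigma(r):=\cY_\sigma\cap\{|z|\leq r\}$. The Milnor number of \eqref{eq:normalform} is $p_1+p_2+p_3-1$. So $\chi(\cY_\sigma(r))=p_1+p_2+p_3$, whereas $\chi(\cY_0(r)\setminus\{o\})=0$. Apply the Chern-Gauss-Bonnet formula to both spaces. The boundary terms on $\{|z|=r\}$ converge as $\sigma\to0$. There is no contribution from the end of $\omega_0$. Indeed, by \cite{Kob,DFS} this end has bounded curvature, finite volume, and cross-sections with bounded second fundamental form and volume tending to zero. Hence
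\[
\lim_{\sigma\to0}\int_{\cY_\sigma(r)}|{\rm Rm}(\omega_\sigma)|^2=8\pi^2(p_1+p_2+p_3)+\int_{\cY_0(r)\setminus\{o\}}|{\rm Rm}(\omega_0)|^2,
\]
and the last integral tends to $0$ with $r$.

The boundary terms at infinity also vanish on the two instantons. So a Taub-NUT space has $\int|{\rm Rm}|^2=8\pi^2$, and the Tian-Yau space has $\int|{\rm Rm}|^2=8\pi^2\chi(M)=8\pi^2(p_1+p_2+p_3)$. By parts (1) and (2), in both cases
\[
\lim_{R\to\infty}\lim_{\sigma\to0}\int_{\mathcal U_{\sigma,R}}|{\rm Rm}(\omega_\sigma)|^2=8\pi^2(p_1+p_2+p_3).
\]
Subtracting the two formulas completes the proof.
\end{proof}

\end{document}
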